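\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
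\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tow}{Tow}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\tr}{tr}

\title[Orlov's dimension conjecture]{Orlov's dimension conjecture in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F08, Secondary 18G80, 14G17}
\keywords{Rouquier dimension, ghosts, $t$-structures, traces}

\begin{document}
\begin{abstract}
We prove Orlov's conjecture on the dimension of derived categories in positive characteristic, together with its arithmetic analogue. If $X$ is a regular separated scheme of finite type over an arbitrary field or over $\Z$, then the Rouquier dimension of $D^b(X)$ is the Krull dimension of $X$. Smoothness and quasi-projectivity are not required, and no resolution of singularities is used.

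We determine the order of nilpotence of a natural ghost operation. Its powers are detected by traces of twisted endomorphisms. We lift a composite of ghosts to a multiply filtered complex, and we show that its trace vanishes by repeatedly applying Koszul duality for a monomial curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Orlov's dimension conjecture predicts how many cones are needed to build every coherent complex on a smooth variety from a single one. For an object $G$ of a triangulated category $\mathcal T$, let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{r+1}$ consist of the summands of extensions of objects of $\langle G\rangle_1$ by objects of $\langle G\rangle_r$. The \emph{Rouquier dimension} $\Rdim\mathcal T$ is the least $n$ such that $\mathcal T=\langle G\rangle_{n+1}$ for some $G$~\cite{Rouquier}.

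\begin{conjecture}[{Orlov \cite[Conjecture~10]{Orlov}}]\label{conj:orlov}
If $X$ is a smooth quasi-projective scheme over a field, then $\Rdim D^b(X)=\dim X$.
\end{conjecture}

Rouquier~\cite{Rouquier} proved that $\dim X\leq\Rdim D^b(X)\leq2\dim X$ and settled the affine case. Orlov~\cite{Orlov} settled curves. Further cases include varieties with suitable tilting objects~\cite{BF}, certain Fermat varieties~\cite{BFK2}, some blow-ups~\cite{Pirozhkov}, examples coming from mirror symmetry~\cite{BC}, and toric varieties~\cite{HHL,FH}. See \cite{LP,Lank} for recent bounds and for the status of the problem.

The closest earlier result is due to Olander~\cite{Olander}. He proved the equality for regular quasi-affine schemes. For a regular projective variety of dimension $n$, he showed that the infinite family of all $\cO(i)$ generates with $n$ cones, and he noted that the conjecture would follow if finitely many of them sufficed.

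In this paper, we prove Conjecture~\ref{conj:orlov} by a method that is insensitive to the characteristic. It applies equally to regular schemes that are not smooth, not quasi-projective, or not defined over a field.

\begin{maintheorem}[Rouquier dimension of regular schemes]\label{thm:main}
Let $X$ be a nonempty regular scheme satisfying one of the following conditions.
\begin{enumerate}
\item $X$ is separated of finite type over a field of arbitrary characteristic.
\item $X$ is separated of finite type over an excellent Dedekind domain, such as $\Z$ or $\Z_p$.
\item $X$ is proper over an excellent regular ring of finite Krull dimension.
\end{enumerate}
Then $\Rdim D^b(X)=\dim X$.
\end{maintheorem}

A map $f$ is a \emph{$G$-ghost} if $\Hom(G[i],f)=0$ for all $i\in\Z$. When $X$ is regular and proper over a field $k$, there is a universal natural $G$-ghost
\[
 \Psi_E:E\longrightarrow C_G(E):=\cofib\bigl(\RHom(G,E)\otimes_kG\to E\bigr).
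\]
We write $\Psi^r_E:E\to C_G^r(E)$ for its $r$-th power. In this case Theorem~\ref{thm:main} takes the following form.

\begin{maintheorem}[Powers of the natural ghost]\label{thm:natural}
Let $X$ be regular and proper of dimension $n$ over a field. For every $G\in D^b(X)$, we have $\Psi^n_E\neq0$ for some $E$. For a suitable $G$, we have $\Psi_E^{n+1}=0$ for all $E$.
\end{maintheorem}

Both results rest on a vanishing theorem that needs no regularity hypothesis. A \emph{trace} is an additive invariant of twisted endomorphisms that vanishes on zero maps (Definition~\ref{def:trace}).

\begin{maintheorem}[Traces of long ghosts]\label{thm:trace}
Let $Y$ be a projective scheme over a noetherian ring $A$, let $M$ be a line bundle on $Y$, and let $n\geq0$. There is a perfect complex $G$ on $Y$ with the following property. Let $Z\subseteq Y$ be the preimage of a closed subset of $\Spec A$, let $E\in D^b_Z(Y)$, and let
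\[
 f:E\longrightarrow E\otimes M[n]
\]
be a composite of $n+1$ $G$-ghosts in $D^b(Y)$. Then every trace on $(D^b_Z(Y),-\otimes M[n])$ vanishes on $(E,f)$.
\end{maintheorem}

\noindent\textbf{Convention.} We work with $\Z$-linear stable $\infty$-categories, or equivalently pretriangulated dg categories. Exact functors are $\Z$-linear, and all operations on sheaves are derived. We write $D(X)$ for quasi-coherent complexes and $D^b(X)$ for bounded complexes with coherent cohomology. A subscript $Z$ imposes support in $Z$. A $t$-structure is named by its aisle $\cU=\cC^{\leq0}$. It is \emph{noetherian} if it is bounded and its heart is noetherian.

\subsection*{Constructions and detections}
Theorem~\ref{thm:natural} has a parallel in the work of Ma--Shi--Xu--Zhang~\cite{MSXZ}, which builds on Ma--Xu~\cite{MX}. They observe that a natural operation vanishing on the detecting objects is a ghost on every object. They detect its powers by an additive invariant, and they read off homological dimensions from the number of nonzero powers. Their ghost is not nilpotent, so their dimensions are infinite. Ours is nilpotent for a suitable $G$. Apart from the naturality principle, no result of theirs is used.

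\medskip\noindent\textbf{(1) Detection by a trace.}
Suppose that $X$ is smooth and projective of dimension $n$. By Serre duality, a nonzero composite of ghosts can be prolonged to a map $f:E\to E\otimes\omega_X[n]$ with nonzero trace. Serre duality was applied to ghosts in~\cite{BF,BFK1}. The trace vanishes if $f$ strictly lowers a finite filtration of $E$, so our task is to find a substitute for such a filtration.

\medskip\noindent\textbf{(2) Dividing a ghost.}
A ghost for a tilting bundle lowers the associated Postnikov filtration by one. Thus $n+1$ ghosts gain one step over the shift $[n]$. Twisting by $\omega_X$, however, changes the $t$-structure. On $(\PP^1)^L$ we arrange Beilinson's $t$-structures~\cite{Beilinson} into $L$ long loops, each of which closes up to the shift $[-1]$. A fixed twist moves a $t$-structure only a short distance along each loop.

The lowered map is the analogue of division by $\tau$ in synthetic spectra~\cite{Pstragowski}. We show that it is again a ghost once $G$ is enlarged. The division can therefore be repeated.

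\medskip\noindent\textbf{(3) Amplifying the gain.}
At this stage there is a gain of at least one full shift, and a small loss along each of many loops. Bounding each loss by a full shift is too crude. Instead we pass to diagrams indexed by the loops, which are modules over the curve $x_1^m=\dots=x_L^m$. Koszul duality gives these diagrams a new family of $t$-structures. The passage doubles the number of loops and triples the gain, so after finitely many repetitions the crude bound is enough. Table~\ref{table} records the count.

The new $t$-structures are modeled on those of linear complexes~\cite{BGS,CW}. Their finiteness comes from Gulliksen's operators~\cite{Gulliksen} and from a Hilbert basis argument as in~\cite{AP}. The loops were suggested by stability conditions near the large volume limit~\cite{Liu,Li}, which do not enter the proofs.

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
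\begin{tabular}{@{}lcc@{}}
\hline
Stage & Number of loops & Gain\\
\hline
The map $f:E\to E\otimes M[n]$ & $0$ & $-n$\\
After $n+1$ divisions & $(n+1)L$ & $n+2$\\
After $j$ amplifications & $2^j(n+1)L$ & $3^j(n+2)$\\
\hline
\end{tabular}
\medskip
\caption{The trace vanishes once the gain exceeds the number of loops.}\label{table}
\end{table}

\subsection*{Organization}
Section~\ref{sec:ghosts} proves the lower bound in Theorem~\ref{thm:main} and reduces Theorem~\ref{thm:trace} to three propositions. Section~\ref{sec:divide} proves the first of them by dividing ghosts. Section~\ref{sec:koszul} proves the other two by Koszul duality. Section~\ref{sec:duality} deduces Theorems~\ref{thm:main} and~\ref{thm:natural} from Grothendieck duality.

\section{Ghosts and traces}\label{sec:ghosts}

In this section, we set up the formalism of traces and prove Theorem~\ref{thm:trace}, assuming three propositions that are established in Sections~\ref{sec:divide} and~\ref{sec:koszul}.

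\subsection{Nonzero composites of ghosts}
Ghosts form a two-sided ideal. The ghost lemma \cite{Christensen,Rouquier} says that if $E\in\langle G\rangle_r$, then every composite of $r$ $G$-ghosts with source $E$ is zero. It gives the following known lower bound (see \cite{Rouquier,Olander,Mifune}).

\begin{proposition}\label{prop:lower}
If $X$ is a separated regular noetherian scheme, then $\Rdim D^b(X)\geq\dim X$.
\end{proposition}
\begin{proof}
Localization does not increase Rouquier dimension, so we may take $X=\Spec S$ with $S$ regular local. Let $z_1,\dots,z_d$ be a regular system of parameters and let $G\in D^b(S)$. Put $E_0=S$. Given $E_{i-1}$, choose $N_i\geq1$ such that $z_i^{N_i}$ kills the $z_i$-power torsion of the finite $S$-module $\Hom^*(G,E_{i-1})$. Let $E_i$ be the cofiber of $z_i^{2N_i}$ on $E_{i-1}$. The composite
\[
 E_i\longrightarrow E_{i-1}[1]\xrightarrow{z_i^{N_i}}E_{i-1}[1]
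\]
is a ghost, because the first arrow takes $\Hom^*(G,E_i)$ into the torsion. These $d$ ghosts compose to the nonzero class of $\prod z_i^{N_i}$ in
\[
 \Ext^d_S(E_d,S)\cong S/(z_1^{2N_1},\dots,z_d^{2N_d}).
\]
Hence $E_d\notin\langle G\rangle_d$.
\end{proof}

\subsection{Traces, towers, and families}

\begin{definition}\label{def:trace}
Let $\Theta$ be an exact autoequivalence of a small stable category $\cC$. The pairs $(E,f:E\to\Theta E)$ form a stable category $\End(\cC;\Theta)$. A \emph{trace} on $(\cC,\Theta)$ is a homomorphism $t$ from $K_0(\End(\cC;\Theta))$ to an abelian group such that $t(E,0)=0$ for all $E$.
\end{definition}

Traces pull back along any exact functor $u:\cC'\to\cC$ equipped with an equivalence $u\Theta'\simeq\Theta u$.

For $L,m\geq1$, let
\[
 \Lambda=\Lambda(L,m)=\Z^L/(me_i-me_j:1\leq i,j\leq L).
\]
Write $y$ for the common class of the $me_i$, and put $\one=\sum e_i$ and $|p|=\sum p_i$. We declare $p\leq p'$ if $p'-p$ is a sum of elements $e_i$. The group $\Lambda/\Z y$ is finite, and so are the fibers of $p\mapsto|p|$. Any two elements have a common upper bound and a common lower bound.

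A diagram $\bF:\Lambda\to\cC$ is a \emph{filtration} if it is zero for $|p|\ll0$ and its transition maps are equivalences for $|p|\gg0$. It is a \emph{tower} if it is zero for $|p|\gg0$ and its transition maps are equivalences for $|p|\ll0$. We obtain stable categories $\Fil_\Lambda(\cC)$ and $\Tow_\Lambda(\cC)$. In both cases, the eventual value defines an exact functor $u$ to $\cC$. For $v\in\Lambda$, define the translation $(T_v\bF)_p=\bF_{p+v}$, so that $uT_v\simeq u$.

Taking the cofiber of the map from $\bF$ to the constant diagram on $u\bF$ gives an exact functor
\begin{equation}\label{eq:fil-tow}
 \Fil_\Lambda(\cC)\longrightarrow\Tow_\Lambda(\cC).
\end{equation}
It is natural in $\cC$ and commutes with $u$ and with translations. The $r$-fold iterates $\Fil^r_\Lambda(\cC)$ and $\Tow^r_\Lambda(\cC)$ consist of diagrams on $\Lambda^r$. We again write $u$ for the eventual value.

\begin{definition}\label{def:family}
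Let $L,c\geq0$, $m\geq1$, and $g\in\Z$. A \emph{family of type $(L,m,c,g)$} for $(\cC,\Theta)$ is a collection of noetherian $t$-structures $\cU_q$ on $\cC$, indexed by $q\in\Z^L$, such that
\[
 \cU_q\subseteq\cU_{q+e_i},\qquad
 \cU_{q+me_i}=\cU_q[-1],\qquad
 \Theta^{-1}\cU_q\subseteq\cU_{q+c\one}[g].
\]
\end{definition}

We think of $L$ as the number of loops, $m$ as their length, $c$ as the loss, and $g$ as the gain. If $L\geq1$, then $\cU_q$ depends only on the class of $q$ in $\Lambda(L,m)$. If $m$ is even, then $q\mapsto\cU_{2q}$ is a family of type $(L,m/2,c,g)$.

\subsection{Proof of Theorem~\ref{thm:trace}}
The first proposition lifts a composite of ghosts to a filtration. The order of the quantifiers matters: the loss $C$ does not depend on $m$.

\begin{proposition}\label{prop:lift}
Let $A$, $Y$, $M$, and $n$ be as in Theorem~\ref{thm:trace}, and put $r=n+1$. There are integers $L,C\geq1$ such that, for every $m\geq1$, some perfect complex $G$ on $Y$ has the following property. Put $\Lambda=\Lambda(L,m)$ and $v=C\one-y$. For all $Z$, $E$, and $f$ as in Theorem~\ref{thm:trace}, there are
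\[
 \bE\in\Fil^r_\Lambda(D^b_Z(Y)),\qquad
 \varphi:\bE\longrightarrow T_{(v,\dots,v)}\bE\otimes M[n]
\]
with $(u\bE,u\varphi)\simeq(E,f)$.
\end{proposition}

The second proposition puts $t$-structures on towers. A translation by $-y$ contributes two shifts to the gain.

\begin{proposition}\label{prop:tower}
Suppose that $(\cC,\Theta)$ has a family of type $(L_0,h,c,g)$. Let $\Lambda=\Lambda(L,2h)$ and $v=c\one-g'y$, where $g'\in\Z$. Then $(\Tow_\Lambda(\cC),\Theta T_v)$ has a family of type $(L_0+L,h,c,g+2g')$.
\end{proposition}

The third proposition says that a positive gain overcomes the loss whenever the loops are long enough.

\begin{proposition}\label{prop:vanish}
Suppose that $(\cC,\Theta)$ has a family of type $(L,m,c,g)$. Suppose also that, for some $j\geq0$,
\[
 3^jg>2^jL,\qquad 2^j\mid m,\qquad m\geq2^jc.
\]
Then every trace on $(\cC,\Theta)$ is zero.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
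Take $r$, $L$, and $C$ from Proposition~\ref{prop:lift}. Choose $j$ with $3^j(n+2)>2^jrL$, and put $h=2^jC$. Let $G$ be the complex supplied by Proposition~\ref{prop:lift} for $m=2h$.

Let $\cC=D^b_Z(Y)$ and $\Theta=-\otimes M[n]$. The standard $t$-structure is a family of type $(0,h,C,-n)$. Applying Proposition~\ref{prop:tower} $r$ times with $g'=1$, we obtain a family of type $(rL,h,C,n+2)$ for
\[
 \bigl(\Tow^r_\Lambda(\cC),\Theta T_{(v,\dots,v)}\bigr).
\]
By Proposition~\ref{prop:vanish}, every trace on this pair is zero. In particular, this holds for the pullback along $u$ of any trace $t$ on $(\cC,\Theta)$. By Proposition~\ref{prop:lift} and~\eqref{eq:fil-tow}, applied in each variable, $(E,f)$ is the image under $u$ of a twisted endomorphism of an iterated tower. Therefore $t(E,f)=0$.
\end{proof}

\section{Dividing a ghost}\label{sec:divide}

In this section, we prove Proposition~\ref{prop:lift}. We move from $Y$ to a product of projective lines, truncate there $r$ times, and then return to $Y$.

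\subsection{Passage to a product of projective lines}
Embed $Y$ in $\PP^N_A$ with $N\geq1$ and coordinates $z_0,\dots,z_N$. Let $P=(\PP^1_A)^L$, with one factor for each pair $i<j$ and coordinates $[w_{ij}:w'_{ij}]$ on that factor. Let $Y'\subseteq Y\times_AP$ be the derived zero locus of the sections $z_iw'_{ij}-z_jw_{ij}$. Its structure sheaf is the Koszul complex of these sections. Denote the projections by $\pi:Y'\to Y$ and $\iota:Y'\to P$.

\begin{lemma}\label{lem:lines}
The map $\iota$ is finite, and $\pi_*\pi^*\simeq\mathrm{id}$. For every perfect complex $G_0$ on $P$, there is a perfect complex $G$ on $Y$ such that $\iota_*\pi^*$ takes $G$-ghosts to $G_0$-ghosts.
\end{lemma}
\begin{proof}
A geometric fiber of $\iota$ lies in a linear subspace of $\PP^N$ on which every pair $z_i,z_j$ is linearly dependent. Such a subspace has at most one point. Since $\iota$ is proper, it is finite.

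Every term of the Koszul complex other than $\cO$ is a sum of line bundles of degree $-1$ on some factor of $P$. Hence $\pi_*\cO_{Y'}\simeq\cO_Y$, and the projection formula gives the second assertion.

Finally, $\pi_*\iota^*G_0^\vee$ is the pushforward of a perfect complex on $Y\times_AP$, so it is perfect. Its dual $G$ satisfies $\RHom(G,E)\simeq\RHom(G_0,\iota_*\pi^*E)$.
\end{proof}

Put $\cB=\iota_*\cO_{Y'}$. This is a connective commutative algebra with bounded coherent cohomology, and $D(Y')$ is the category of $\cB$-modules in $D(P)$. We regard complexes on $Y'$ as complexes on $P$ without writing $\iota_*$, and we also write $M$ for $\pi^*M$. Both $\pi^*$ and $\pi_*$ preserve bounded coherent complexes and supports over $\Spec A$.

\subsection{Loops of Beilinson $t$-structures}
Fix $m\geq1$. For an integer $p=q+jm$ with $0\leq q<m$, consider
\[
 V_p=\bigl(\cO(-q)\oplus\cO(-q-1)\bigr)[-j]\in D(\PP^1_A).
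\]
For $p\in\Lambda=\Lambda(L,m)$, put $V_p=V_{p_1}\boxtimes\dots\boxtimes V_{p_L}$. This is a tilting object~\cite{Beilinson}: the functor $\RHom(V_p,-)$ identifies $D(P)$ with the derived category of a finite $A$-algebra, and $D^b(P)$ with its bounded derived category of finite modules.

Let $\cU_p$ be the resulting $t$-structure on $D(P)$. Its aisle is generated by $V_p$ under colimits and extensions. Its truncations preserve $D^b(P)$ and commute with localization on $A$. We have $\cU_{p+y}=\cU_p[-1]$.

\begin{lemma}\label{lem:loops}
If $p\leq p'$, then $\cU_p\subseteq\cU_{p'}$. If $F\in D^b(P)$ has cohomology in nonpositive degrees, then for all sufficiently large $c$ we have
\[
 F\otimes\cU_p\subseteq\cU_{p+c\one}\qquad(m\geq1,\ p\in\Lambda(L,m)).
\]
\end{lemma}
\begin{proof}
First let $L=1$ and $0\leq q<m$. Every line bundle lies in $\cU_m=\cU_0[-1]$. Together with the sequence
\[
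 0\to\cO(-q-2)\to\cO(-q-1)^2\to\cO(-q)\to0,
\]
this gives $\cU_q\subseteq\cU_{q+1}$.

Next let $0\leq d\leq c$. If $q+c<m$, then $\cO(-d)\otimes V_q=V_{q+d}\in\cU_{q+c}$. Otherwise $\cO(-d)\otimes V_q\in\cU_m\subseteq\cU_{q+c}$. By the K\"unneth formula, for general $L$ we obtain the first assertion and
\[
 \cO(-d)\otimes\cU_p\subseteq\cU_{p+c\one}\qquad(d\in\{0,\dots,c\}^L).
\]
For $c\gg0$, Serre vanishing places $F$ in the aisle of the tilting bundle $\bigoplus\cO(-d)$, where $d$ runs over $\{c-1,c\}^L$. This condition does not involve $m$, and the second assertion follows.
\end{proof}

Fix $c\geq1$ for which Lemma~\ref{lem:loops} holds with both $F=\cB$ and $F=\iota_*M^{-1}$.

\begin{lemma}\label{lem:divided}
For every perfect complex $G'$ on $P$, there is a perfect complex $G''$ with the following property. Let $f:F\to F'$ be a $G''$-ghost, and consider any one of the $t$-structures $\cU_p$. Then $f$ is zero on cohomology objects, and for all $i$, every map
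\[
 f^\flat:\tau^{\leq i}F\longrightarrow\tau^{\leq i-1}F'
\]
compatible with $f$ is a $G'$-ghost.
\end{lemma}
\begin{proof}
There are finitely many $\cU_p$ up to shift, so it suffices to treat one. Identify $D(P)$ with the corresponding derived category of modules, and represent $G'$ by a bounded complex of finite projective modules. Let $G''$ be the sum of $V_p$ and the finitely many brutal truncations $\sigma^{\leq j}G'$. The summand $V_p$ gives the vanishing on cohomology.

Let $Q$ be a shift of $G'$, and let $a:Q\to\tau^{\leq i}F$ be a map. Its restriction to $\sigma^{\geq i+1}Q$ is zero, so it factors through some $a':\sigma^{\leq i}Q\to\tau^{\leq i}F$. Since $f$ is a $G''$-ghost, $f^\flat a'$ becomes zero in $F'$. It therefore factors through $(\tau^{\geq i}F')[-1]$. This object lies in degrees at least $i+1$, so $f^\flat a'=0$.
\end{proof}

\subsection{Iterated truncation}
The truncations for $\cU_p$ do not preserve $\cB$-modules. They do preserve modules over a Rees algebra, which we now introduce.

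Give $\Fun(\Z,D(P))$ the Day convolution product. Write $\bF(j)$ for the translate by $j$, and $x:\bF\to\bF(1)$ for the transition map. Let $\bB$ be the commutative algebra that is $\cB$ in degrees at least zero and is zero in negative degrees. For $F\in D(P)$, let $F_{[0]}$ be $F$ concentrated in degree zero. Define
\[
 \bS=\bB\times_{\cB_{[0]}}\cO_{[0]}.
\]
Thus $\bS$ is $\cO_P$ in degree zero and $\cB$ in positive degrees. The cofiber $\mathbf J$ of $\bS\to\bB$ is restricted from $\cO_{[0]}$. Hence $x$ is null on the $\bS$-module $\mathbf J$.

Put $\Gamma=\Lambda^r$, $\mathbf c=(c\one,\dots,c\one)$, and $\mathbf y=(y,\dots,y)$. The category $\Fun(\Z,D(P))$ acts on $\Fun(\Gamma,D(P))$ through $j\mapsto j\mathbf c$, so that $\bM(1)=T_{\mathbf c}\bM$. If $I$ is the fiber of $\cO_P\to\cB$, then
\begin{equation}\label{eq:rees}
 \bS\otimes\bM\simeq\cofib\bigl(I\otimes\bM(-1)\to\bM\bigr).
\end{equation}
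Let $\cM$ be the category of $\bS$-modules in $\Fun(\Gamma,D(P))$. The category of $\bB$-modules is $\Fun(\Gamma,D(Y'))$. The colimit over $\Gamma$ defines $u:\cM\to D(Y')$, and $u(\bB\otimes_\bS\bM)\simeq u\bM$.

\begin{lemma}\label{lem:rees}
For $1\leq j\leq r$, there is a $t$-structure on $\cM$ for which evaluation at each $p=(p^1,\dots,p^r)\in\Gamma$ is $t$-exact with respect to $\cU_{p^j}$. If $\bL=(\bB\otimes M^{-1})(-1)$, then $\bL\otimes_\bS-$ is right $t$-exact for each of these $t$-structures.
\end{lemma}
\begin{proof}
Let $\mathbf V_p$ be the diagram that is $V_{p^j}$ at all $p'\geq p$ and zero elsewhere. Take the $t$-structure generated by the compact objects $\bS\otimes\mathbf V_p$ \cite[Proposition~1.4.4.11]{HA}. By adjunction, its coaisle is detected pointwise.

By~\eqref{eq:rees}, the value of $\bS\otimes\mathbf V_p$ at $p'$ is $\cB\otimes V_{p^j}$ if $p'\geq p+\mathbf c$. It is $V_{p^j}$ at the remaining $p'\geq p$, and zero elsewhere. By Lemma~\ref{lem:loops}, this value lies in $\cU_{p'^j}$. Hence evaluation is $t$-exact. As the evaluations are jointly conservative, the aisle is also detected pointwise.

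The functor $\bL\otimes_\bS-$ takes $\bS\otimes\mathbf V_p$ to the diagram that is $\iota_*M^{-1}\otimes V_{p^j}$ at all $p'\geq p+\mathbf c$ and zero elsewhere. This diagram is connective by the choice of $c$.
\end{proof}

Write $\tau_j^{\leq i}$ for the corresponding truncations. For $E\in D^b(Y)$, let $\underline E\in\cM$ be the constant diagram on $\pi^*E$, and define
\[
 W^i(E)=\tau_r^{\leq i}\cdots\tau_1^{\leq i}\underline E.
\]
A bounded complex lies in the aisle $\cU_p$ for $|p|\gg0$, and its truncation is zero for $|p|\ll0$. By induction on the number of truncations, $W^i(E)$ belongs to $\Fil^r_\Lambda(D^b(P))$. It is supported over any closed subset of $\Spec A$ over which $E$ is supported. Moreover,
\begin{equation}\label{eq:W}
 uW^i(E)\simeq\pi^*E,\qquad W^i(E[n])\simeq W^{i+n}(E)[n],\qquad W^{i-1}(E)\simeq T_{-\mathbf y}W^i(E).
\end{equation}

\begin{lemma}\label{lem:iterate}
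There is a perfect complex $G$ on $Y$ such that every $G$-ghost $f:E\to E'$ in $D^b(Y)$ lifts, for all $i$, to a map $W^i(E)\to W^{i-1}(E')$ in $\cM$ with eventual value $\pi^*f$.
\end{lemma}
\begin{proof}
Put $G_r=0$, and obtain $G_{j-1}$ from $G_j$ by Lemma~\ref{lem:divided}. Obtain $G$ from $G_0$ by Lemma~\ref{lem:lines}. We construct maps
\[
 f_j:\tau_j^{\leq i}\cdots\tau_1^{\leq i}\underline E\longrightarrow
 \tau_j^{\leq i-1}\cdots\tau_1^{\leq i-1}\underline E'
\]
that are pointwise $G_j$-ghosts with eventual value $\pi^*f$. For $j=0$, take the constant map.

Given $f_{j-1}$, Lemma~\ref{lem:divided} shows that it is pointwise zero on cohomology objects for the $j$-th $t$-structure. The evaluations are exact and jointly conservative on the heart, hence jointly faithful. Thus $H^i(f_{j-1})=0$ in $\cM$, and $\tau_j^{\leq i}f_{j-1}$ lifts through $\tau_j^{\leq i-1}$ of the target. By Lemma~\ref{lem:divided} again, the lift $f_j$ is a pointwise $G_j$-ghost. The map $f_r$ is the one we want.
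\end{proof}

\subsection{Return to $Y$}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
The object $\bB\otimes_\bS\bL$ of $\Fun(\Z,D(Y'))$ has colimit $M^{-1}$, which is compact in $D(Y')$. For some $c'\geq1$, there is therefore a map
\begin{equation}\label{eq:section}
 (\bB\otimes M^{-1})(-c')\longrightarrow\bB\otimes_\bS\bL
\end{equation}
that induces the identity on colimits. Neither $c$ nor $c'$ depends on $m$. Put $C=c(c'+n)$, and take $G$ from Lemma~\ref{lem:iterate}.

Let $f:E\to E\otimes M[n]$ be a composite of $n+1$ $G$-ghosts. By Lemma~\ref{lem:iterate} and~\eqref{eq:W}, it lifts to
\[
 W^0(E)\longrightarrow W^{-n-1}(E\otimes M[n])\simeq T_{-\mathbf y}W^0(E\otimes M)[n].
\]
The functor $\bL\otimes_\bS-$ takes $\underline{E\otimes M}$ to $\underline E$. Being right $t$-exact, it admits a natural map past each truncation, and so we obtain
\[
 \bL\otimes_\bS W^0(E\otimes M)\longrightarrow W^0(E).
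\]
Put $\bF=\bB\otimes_\bS W^0(E)\in\Fun(\Gamma,D(Y'))$. Extending scalars in the last two displays and using~\eqref{eq:section}, we get a map
\begin{equation}\label{eq:unbounded}
 \bF\longrightarrow T_{-\mathbf y}\bF(c')\otimes M[n]
\end{equation}
whose colimit is $\pi^*f$.

The diagram $\bF$ need not be bounded below. We truncate it using the standard $t$-structure on $D(Y')$. It is the realization of the bar construction with terms $\bB\otimes\bS^{\otimes j}\otimes W^0(E)$. By~\eqref{eq:rees}, each term is an iterated filtration with coherent cohomology. The terms have a common upper bound on their cohomology, since $I[1]$ is connective. Thus each $\tau^{\geq i}\bF$ is computed by a finite skeleton. It follows that $\tau^{\geq i}\bF$ lies in $\Fil^r_\Lambda(D^b(Y'))$ and is supported over $Z$.

Now consider the cofiber sequence
\[
 W^0(E)\longrightarrow\bF\longrightarrow\mathbf J\otimes_\bS W^0(E).
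\]
The first term is uniformly bounded, and $x$ is null on the third. Hence $x$ acts by zero on $H^i(\bF)$ for $i\ll0$. Choose $i_0$ such that this holds for all $i<i_0+n$, and put $\bE'=\tau^{\geq i_0}\bF$. Then $u\bE'\simeq\pi^*E$, and \eqref{eq:unbounded} induces
\[
 \bE'\longrightarrow T_{-\mathbf y}(\tau^{\geq i_0+n}\bF)(c')\otimes M[n].
\]
The fiber of $\bE'\to\tau^{\geq i_0+n}\bF$ has at most $n$ cohomology objects, each killed by $x$. So $x^n$ is null on this fiber, and $x^n:\bE'\to\bE'(n)$ factors through $\tau^{\geq i_0+n}\bF$. Composing gives
\[
 \varphi':\bE'\longrightarrow T_{-\mathbf y}\bE'(c'+n)\otimes M[n]
 =T_{(v,\dots,v)}\bE'\otimes M[n]
\]
with $u\varphi'\simeq\pi^*f$. By Lemma~\ref{lem:lines}, the pair $(\bE,\varphi)=(\pi_*\bE',\pi_*\varphi')$ has the required properties.
\end{proof}

\section{Koszul $t$-structures on towers}\label{sec:koszul}

In this section, we prove Propositions~\ref{prop:tower} and~\ref{prop:vanish}. Fix $\Lambda=\Lambda(L,2h)$ and
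\[
 R=\Z[x_1,\dots,x_L]/(x_j^{2h}-x_1^{2h}:2\leq j\leq L),\qquad\deg x_i=e_i.
\]
The group $R_p$ is $\Z$ if $p\geq0$ and is zero otherwise. Thus graded $R$-modules are the same as diagrams of abelian groups on $\Lambda$.

Let $\cC$ have a noetherian $t$-structure, and let $\cC^+$ be the category of diagrams $\bT:\Lambda\to\cC$ that vanish for $|p|\gg0$. For $\bT\in\cC^+$, the assignment $R(-p)\mapsto\bT_p$ extends to an exact contravariant functor $\RHom(-,\bT)$ with values in $\cC$. It is defined on all bounded complexes of finite graded $R$-modules. Indeed, only the restriction to some set $\{|p|\leq\beta\}$ matters, and there every such complex has a finite projective resolution.

\subsection{Linear resolutions}
Fix $a\in\Z^L$. Define the \emph{level} of $p\in\Lambda$ and its distances to the next walls by
\[
 \lambda(p)=\sum_{i=1}^L\Bigl\lfloor\frac{p_i-a_i}h\Bigr\rfloor,\qquad
 \ell_i(p)=h-\bigl((p_i-a_i)\bmod h\bigr)\in\{1,\dots,h\}.
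\]
The level is monotone, and $\lambda(p+y)=\lambda(p)+2$. Put
\[
 N_p=R(-p)\big/\bigl(x_1^{\ell_1(p)},\dots,x_L^{\ell_L(p)}\bigr),\qquad Q_p=N_p[\lambda(p)].
\]
The module $N_p$ is free over $\Z$. Its support is a box on which the level is constant.

Write $\ell_i=\ell_i(p)$. The equations of $R$ form a regular sequence contained in the ideal generated by the regular sequence $x_1^{\ell_1},\dots,x_L^{\ell_L}$. By Tate~\cite[Theorem~4]{Tate}, $N_p$ therefore has the free resolution
\[
 F_p=R(-p)\langle\xi_1,\dots,\xi_L;\zeta_2,\dots,\zeta_L\rangle,\qquad
 d\xi_i=x_i^{\ell_i},\quad d\zeta_j=x_j^{2h-\ell_j}\xi_j-x_1^{2h-\ell_1}\xi_1.
\]
Here $\xi_i$ is an exterior variable of homological degree one and internal degree $\ell_ie_i$. The variable $\zeta_j$ is a divided power variable of homological degree two and internal degree $y$. Consequently,
\begin{equation}\label{eq:linear}
 \text{every generator of $F_p$ in homological degree $s$ has level $\lambda(p)+s$.}
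\end{equation}

\begin{lemma}\label{lem:koszul-t}
There is a $t$-structure on $\cC^+$ for which all the functors $\RHom(Q_p,-)$ are $t$-exact. These functors are jointly conservative.
\end{lemma}
\begin{proof}
Let $J=\{p:\alpha\leq\lambda(p)\leq\beta\}$, a finite poset. Let $\Perf(J)$ be the category of perfect complexes of diagrams of abelian groups on $J$. For $p\in J$, the module $N_p$ is supported on $J$, and the restriction of $F_p$ to $J$ is a finite projective resolution of it.

By~\eqref{eq:linear}, the complex $\Hom(F_p,N_{p'})$ is concentrated in degree $\lambda(p')-\lambda(p)$, where it is a finite free abelian group. Thus $Q_J=\bigoplus_{p\in J}Q_p$ has no self-extensions of nonzero degree, and $B_J=\End(Q_J)$ is finite free over $\Z$.

The object $Q_J$ generates $\Perf(J)$. Indeed, $N_p$ has a filtration whose quotients are copies of $\Z$ placed at $p$ and at larger elements of $J$. By descending induction, we obtain $\Z$ placed at each point of $J$, and then all projective diagrams.

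It follows that $\Perf(J)\simeq\Perf(B_J)$. Since $\Fun(J,\cC)$ is the category of exact functors $\Perf(J)^{\mathrm{op}}\to\cC$, the functor $\RHom(Q_J,-)$ identifies it with the category of $B_J$-modules in $\cC$. The monad $B_J\otimes-$ is $t$-exact, so this module category has a $t$-structure for which the forgetful functor is $t$-exact and conservative.

The object $\RHom(Q_p,\bT)$ depends only on the values of $\bT$ at levels at least $\lambda(p)$, and it vanishes if these values do. Thus restriction to a larger $\alpha$ and extension by zero to a larger $\beta$ are $t$-exact. The category $\cC^+$ is obtained by taking the limit as $\alpha\to-\infty$ and then the union over $\beta$. It inherits the required $t$-structure.
\end{proof}

\subsection{Finite generation}
The operators $\chi_j=\partial/\partial\zeta_j$ are commuting chain maps $F_p\to F_{p+y}[2]$. They give maps $Q_p\to Q_{p+y}$. For $\bT\in\cC^+$, the collection
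\[
 \bH(\bT)=\bigl(H^i\RHom(Q_p,\bT)\bigr)_{(i,p)\in\Z\times\Lambda}
\]
is therefore a graded module over $\Z[\chi_2,\dots,\chi_L]$ in the heart of $\cC$. Each $\chi_j$ has degree $(0,-y)$. We call such a module \emph{finite} if it is generated by finitely many of its components.

Finite modules are noetherian, by the usual proof of the Hilbert basis theorem (compare~\cite{AP}). To recall it, let $B$ be an object of the heart. A graded submodule of $B\otimes\Z[\chi]$ has a leading coefficient subobject of $B$ at each monomial, for the lexicographic order. These subobjects increase under divisibility of monomials, and they detect strict inclusions of submodules. By Dickson's lemma, a strictly increasing chain of submodules would give a strictly increasing chain in $B$.

\begin{lemma}\label{lem:finite}
An object $\bT\in\cC^+$ is a tower if and only if $\bH(\bT)$ is finite.
\end{lemma}
\begin{proof}
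For $1\leq j\leq L$, let $F_p^j\subseteq F_p$ be the common kernel of $\chi_2,\dots,\chi_j$. Then $F_p^1=F_p$, and $K_p=F_p^L$ is the Koszul complex on $x_1^{\ell_1},\dots,x_L^{\ell_L}$. There are short exact sequences
\[
 0\longrightarrow F_p^j\longrightarrow F_p^{j-1}\xrightarrow{\chi_j}F_{p+y}^{j-1}[2]\longrightarrow0
\]
compatible with all the operators. Define $\bH^j$ like $\bH(\bT)$, using $F_p^j$ in place of $F_p$. Up to regrading, $\bH^j$ is an extension of the kernel of $\chi_j$ on $\bH^{j-1}$ by its cokernel.

If $\bH^{j-1}$ is finite, then so is $\bH^j$. Conversely, if $\bH^j$ is finite, then so is its submodule $\bH^{j-1}/\chi_j$. Since $\bH^{j-1}$ vanishes for $|p|\gg0$, descending induction on $|p|$ shows that $\bH^{j-1}$ is finite. The operators act by zero on $\bH^L$, and the $t$-structure of $\cC$ is bounded. We conclude that $\bH(\bT)$ is finite exactly when
\begin{equation}\label{eq:koszul-vanish}
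 \RHom(K_p,\bT)=0\qquad(|p|\ll0).
\end{equation}

A tower satisfies~\eqref{eq:koszul-vanish}. For the converse, let $K(p,\ell)$ denote the Koszul complex on $x_1^{\ell_1},\dots,x_L^{\ell_L}$ generated in degree $p$. For $\ell_i>1$, there is a cofiber sequence
\[
 K(p+e_i,\ell-e_i)\longrightarrow K(p,\ell)\longrightarrow K\bigl(p,\ell-(\ell_i-1)e_i\bigr).
\]
These sequences build $K(p,\one)$ from the $K_{p'}$ with $p'$ in the support of $N_p$. They also build $K(p,2h\one)$ from the $K(p',\one)$ with $|p'-p|$ bounded. The complex $K(p,2h\one)$ is the Koszul complex on $L$ copies of the same element. So it contains the cofiber of $R(-p-y)\to R(-p)$ as a summand.

Thus~\eqref{eq:koszul-vanish} implies that $\bT_p\to\bT_{p+y}$ is an equivalence for $|p|\ll0$. The two-out-of-six property for $p\leq p+e_i\leq p+y\leq p+e_i+y$ shows that $\bT$ is a tower.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
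Fix $q\in\Z^{L_0}$ and $a\in\Z^L$, and apply the preceding constructions to $\cU_q$ and $a$. Truncation in $\cC^+$ replaces $\bH(\bT)$ by the summand with $i$ in a given range. By Lemma~\ref{lem:finite}, the $t$-structure of Lemma~\ref{lem:koszul-t} therefore restricts to $\Tow_\Lambda(\cC)$.

The restriction is bounded, because a finite module involves only finitely many $i$. Its heart is noetherian, because $\bH$ is an exact conservative functor from the heart to finite modules. Denote this $t$-structure by $\cV_{q,a}$, and record the dependence of $N_p$ and $Q_p$ on $a$ by a superscript.

The definitions give
\[
 \cV_{q,a}\subseteq\cV_{q+e_i,a},\qquad
 \cV_{q+he_i,a}=\cV_{q,a}[-1]=\cV_{q,a+he_i},\qquad
 T_{-w}\cV_{q,a}=\cV_{q,a+w}
\]
for $w\in\Z^L$. Representing $v$ by $c\one-2hg'e_1$, we deduce
\[
 (\Theta T_v)^{-1}\cV_{q,a}\subseteq\cV_{q+c\one,a+c\one}[g+2g'].
\]

It remains to prove $\cV_{q,a}\subseteq\cV_{q,a'}$ for $a'=a+e_i$. Passing to coaisles, it suffices to build each $Q^a_p$ by extensions from nonnegative shifts of objects $Q^{a'}_{p'}$. Put $\ell=\ell_i(p)$, computed with respect to $a$. There are two cases.
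\begin{enumerate}
\item Suppose that $\ell<h$. There is an exact sequence
\[
 0\longrightarrow N^{a'}_{p+\ell e_i}\longrightarrow N^{a'}_p\longrightarrow N^a_p\longrightarrow0.
\]
The $a'$-levels of $p$ and $p+\ell e_i$ both equal the $a$-level of $p$. Thus $Q_p^a$ is an extension of $Q^{a'}_{p+\ell e_i}[1]$ by $Q_p^{a'}$.
\item Suppose that $\ell=h$. The $a'$-level of $p$ is one less than its $a$-level. If $h=1$, then $Q_p^a=Q_p^{a'}[1]$. Otherwise there is an exact sequence
\[
 0\longrightarrow N^a_{p+e_i}\longrightarrow N^a_p\longrightarrow N^{a'}_p\longrightarrow0.
\]
Thus $Q_p^a$ is an extension of $Q_p^{a'}[1]$ by $Q^a_{p+e_i}$, and the first case applies to the latter.\qedhere
\end{enumerate}
\end{proof}

\subsection{Amplifying the gain}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
Suppose first that $g>L$. Since $c\leq m$, we have
\[
 \Theta^{-1}\cU_0\subseteq\cU_{m\one}[g]=\cU_0[g-L]\subseteq\cU_0[1].
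\]
Using $\cU_0$, this says that $\Theta\cC^{\geq0}\subseteq\cC^{\geq1}$. For any $f:E\to\Theta E$, the composite $\tau^{\leq i}E\to\Theta\tau^{>i}E$ is null. So $f$ extends to a twisted endomorphism of the cofiber sequence $\tau^{\leq i}E\to E\to\tau^{>i}E$. If $E$ is concentrated in one degree, then $f=0$. Induction on the amplitude of $E$ shows that all traces vanish.

We now argue by induction on $j$. The case $j=0$ has just been treated, so we may assume that $j\geq1$ and $L\geq g\geq1$. Put $\Lambda=\Lambda(L,m)$, $v=c\one-gy$, and $\Theta'=\Theta T_v$. The pair $(\cC,\Theta)$ also has a family of type $(L,m/2,c,g)$. By Proposition~\ref{prop:tower}, the pair $(\Tow_\Lambda(\cC),\Theta')$ has a family of type
\[
 (2L,\,m/2,\,c,\,3g).
\]
This type satisfies the hypotheses for $j-1$, so every trace on $(\Tow_\Lambda(\cC),\Theta')$ is zero. It remains to lift each $(E,f)$ along $u$.

The category $\Fun(\Lambda,\cC)$ has a $t$-structure that is given at $p$ by $\cU_p$. Orthogonality holds because $\cU_p\subseteq\cU_{p'}$ for $p\leq p'$. For the same reason, the pointwise truncations assemble into diagrams \cite[Proposition~7.3.2.6, dualized]{HA}. The inclusion $\Theta^{-1}\cU_{p-v}\subseteq\cU_p$ says that $\Theta'^{-1}$ is right $t$-exact. Hence $\Theta'$ is left $t$-exact.

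Let $\underline E$ be the constant diagram on $E$, and put $\bT=\tau^{\geq1}\underline E$. As the $t$-structures are bounded, $\bT$ is a tower with $u\bT\simeq E$. The map
\[
 \underline E\xrightarrow{f}\Theta'\underline E\longrightarrow\Theta'\bT
\]
has target in degrees at least one, so it factors through a map $\varphi:\bT\to\Theta'\bT$. We have $u\varphi\simeq f$, as required.
\end{proof}

\section{Duality and Rouquier dimension}\label{sec:duality}

In this section, we deduce Theorems~\ref{thm:main} and~\ref{thm:natural} from the following bound.

\begin{theorem}\label{thm:upper}
Let $A$ be an excellent regular ring of finite Krull dimension. Let $X$ be an integral proper $A$-scheme, and let $U\subseteq X$ be a nonempty regular open subscheme. Then $\Rdim D^b(U)\leq\dim X$.
\end{theorem}

Let $\omega$ be the dualizing complex of $X$ relative to $A$. Since $U$ is regular and connected, $\omega|_U$ is a shift of a line bundle. Blow up an ideal defining $X\setminus U$ and a fractional ideal extending this line bundle. This does not change $U$ or increase $\dim X$. We may therefore assume that $X\setminus U$ is the support of an effective Cartier divisor $D$, possibly empty, and that $\omega|_U\simeq M[e]|_U$ for a line bundle $M$ on $X$ and an integer $e$.

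Let $s$ be the canonical section of $\cO(D)$. For $F,F'\in D^b(X)$, we have
\begin{equation}\label{eq:denominators}
 \Hom_U(F,F')=\varinjlim_j\Hom_X(F,F'(jD)).
\end{equation}
After twisting $M$ by a multiple of $D$, there are thus an integer $b\geq0$ and maps
\[
 \omega\xrightarrow{\alpha}M[e]\xrightarrow{\beta}\omega(bD),\qquad\beta\alpha=s^b.
\]
When composing maps or taking traces, we suppress the evident twists by multiples of $D$. If $U=X$ is projective, the reader may take $s=1$ and skip Lemma~\ref{lem:annihilate}.

\subsection{Traces of coherent complexes}
Let $\fm\subseteq A$ be a maximal ideal with preimage $Z\subseteq X$. Let $F\in\Perf_Z(X)$ and $N\in D(X)$. A map $f:F\to F\otimes N$ is an element of $H^0_Z(X,F^\vee\otimes F\otimes N)$, and evaluation gives
\[
 \tr_Z(f)\in H^0_Z(X,N).
\]
This trace is natural in $N$, cyclic, and multiplicative.

It is also additive (compare~\cite{May}). A twisted endomorphism of a cofiber sequence is a twisted endomorphism of a dualizable object in $\Fun(\Z,D(X))$, with coefficient $R\Gamma_ZN$ placed in degrees at least zero. Its trace lies in $H^0_Z(X,N)$. The colimit functor and the associated graded functor are symmetric monoidal, and both induce the identity on this group.

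We need to extend $\tr_Z$ to complexes that are not perfect along $D$.

\begin{lemma}\label{lem:annihilate}
There is an integer $a\geq0$ such that, for every $F\in D^b(X)$, the map $s^a:F\to F(aD)$ factors through a perfect complex. If $F\in D^b_Z(X)$, it factors through an object of $\Perf_Z(X)$.
\end{lemma}
\begin{proof}
A quasi-compact separated quasi-excellent scheme of finite dimension satisfies $D^b(X)=\langle F_0\rangle_j$ for some $F_0$ and $j$, by Aoki~\cite{Aoki}. By~\cite[Theorem~4.1]{LN}, there is a map from a perfect complex to $F_0$ whose cofiber $F_1$ lies in arbitrarily negative degrees. Since $F_0|_U$ is perfect, we may arrange that $F_0\to F_1$ vanishes on $U$. By~\eqref{eq:denominators}, this map is killed by some $s^{a_0}$.

Thus $s^{a_0}$ is zero on $F_0$ in the quotient $D^b(X)/\Perf(X)$. Exponents of annihilation add in cofiber sequences, so $a=ja_0$ works for all objects.

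If $F$ is supported on $Z$, a map from $F$ to a perfect complex $P$ factors through $R\Gamma_ZP$. The latter is a sequential colimit of uniformly bounded complexes $K^\vee\otimes P$, with $K$ a Koszul complex on powers of generators of $\fm$. The map factors through one of them.
\end{proof}

\begin{lemma}\label{lem:trace}
For every line bundle $M_0$ and every integer $n_0$, there is a trace $t$ on $(D^b_Z(X),-\otimes M_0[n_0])$, with values in $H^{n_0}_Z(X,M_0(4aD))$, such that
\[
 t(F\otimes V,f\otimes1)=s^{4a}\tr_Z(f)
\]
whenever $F\in\Perf_Z(X)$ and $V\in D^b(X)$ has generic rank one.
\end{lemma}
\begin{proof}
Given $(F,f)$, choose a factorization $F\xrightarrow{i}P\xrightarrow{p}F(2aD)$ of $s^{2a}$ with $P\in\Perf_Z(X)$. Define
\[
 t(F,f)=s^{2a}\tr_Z(ifp).
\]
For a second factorization $(i',p')$, cyclicity gives
\[
 s^{2a}\tr_Z(ifp)=\tr_Z(ifp'i'p)=\tr_Z(i'pifp')=s^{2a}\tr_Z(i'fp').
\]
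So $t$ is well defined, and $t(F,0)=0$.

Let $F_1\to F\to F_2$ be a cofiber sequence. In the category of arrows, $(F_1\to F)$ is an extension of $(0\to F_2)$ by $(F_1=F_1)$. By Lemma~\ref{lem:annihilate}, the map $s^{2a}$ on this arrow factors through an arrow in $\Perf_Z(X)$. We may thus choose the factorizations compatibly for the whole cofiber sequence. Additivity of $t$ now follows from additivity of $\tr_Z$.

For the last assertion, factor $s^{2a}$ on $V$ as $pi$ through a perfect complex, and tensor this factorization with $F$. This gives
\[
 t(F\otimes V,f\otimes1)=s^{2a}\tr(ip)\tr_Z(f).
\]
By cyclicity, the section $\tr(ip)$ of $\cO(2aD)$ equals $s^{2a}$ at the generic point. Since $X$ is integral, $\tr(ip)=s^{2a}$.
\end{proof}

\subsection{Detecting a nonzero map}

\begin{lemma}\label{lem:detect}
Let $\eta:E\to F$ be a nonzero map of perfect complexes on $X$. There are a maximal ideal $\fm$ of some height $d$, a Koszul complex $K$ on $A$ supported at $\fm$, and a map $g:F\otimes K\to E\otimes\omega[d]$ such that
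\[
 \tr_Z(\eta'g)\neq0\quad\text{in }H^0_Z(X,\omega[d]).
\]
Here $\eta'$ is the composite $E\to F\to F\otimes K$. Moreover, $0\leq e+d\leq\dim X$.
\end{lemma}
\begin{proof}
The $A$-module $\Hom(E,F)$ is finite. Choose $\fm$ at which $\eta$ is nonzero, and let $z\in\fm$. By Krull's intersection theorem, $\eta$ is not divisible by $z^j$ at $\fm$ for $j\gg0$. Its composite with the map to the cofiber of $z^j$ on $F$ is then nonzero at $\fm$. Repeating this for a set of generators of $\fm$ gives $K$ with $\eta'\neq0$.

Put $H=E^\vee\otimes F\otimes K$. The complex $R\Gamma(X,H)$ has cohomology of finite length, supported at $\fm$. Grothendieck duality and local duality give
\[
 \Hom(H,\omega[d])\cong\Hom_A\bigl(R\Gamma(X,H),A[d]\bigr)\cong\Hom_A\bigl(H^0(X,H),H^d_\fm(A)\bigr).
\]
The functional attached to $g:H\to\omega[d]$ is the composite
\[
 H^0(X,H)=H^0_Z(X,H)\xrightarrow{g}H^0_Z(X,\omega[d])\longrightarrow H^d_\fm(A).
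\]
Up to sign, the first arrow sends $\eta'$ to $\tr_Z(\eta'g)$. Since $H^d_\fm(A)$ is the injective hull of $A/\fm$, some $g$ is nonzero on $\eta'$.

The set $Z$ is nonempty, so it has a closed point $\mathfrak p$. By duality, $\omega[d]$ is a normalized dualizing complex for the local domain $\cO_{X,\mathfrak p}$. Its generic stalk therefore lies in degree $-\dim\cO_{X,\mathfrak p}$. Hence $e+d=\dim\cO_{X,\mathfrak p}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $n=\dim X$, and let
\[
 N=(n+1)a+4a+b,\qquad M_0=M(-(4a+b)D).
\]
By Chow's lemma, there is a proper birational map $\rho:Y\to X$ with $Y$ projective over $A$. Let $G_Y$ be the sum of the complexes given by Theorem~\ref{thm:trace} for $\rho^*M_0$ and the shifts $0,\dots,n$. By Lemma~\ref{lem:annihilate}, the map $s^a$ on $\rho_*G_Y^\vee$ factors through a perfect complex $P$.

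For $E\in\Perf(X)$, we have $\Hom^*(G_Y,\rho^*E)=H^*(X,\rho_*G_Y^\vee\otimes E)$. Therefore
\begin{equation}\label{eq:pullback}
 \rho^*(s^a\gamma)\text{ is a $G_Y$-ghost whenever $\gamma$ is a $P^\vee$-ghost in $\Perf(X)$.}
\end{equation}
Define
\[
 G=\bigoplus_{i=0}^nP^\vee\otimes M^{-1}\bigl((N-ia)D\bigr).
\]

We claim that every composite $\eta=\eta_n\cdots\eta_0:E\to F$ of $n+1$ $G$-ghosts in $\Perf(X)$ satisfies $s^N\eta=0$. Suppose not, and apply Lemma~\ref{lem:detect} to $s^N\eta$. After replacing $F$ by $F\otimes K$ and changing $\eta_n$ accordingly, we have $F\in\Perf_Z(X)$ and a map $g:F(ND)\to E\otimes\omega[d]$ with
\begin{equation}\label{eq:nonzero}
 s^N\tr_Z(\eta g)\neq0.
\end{equation}
Put $n_0=e+d\leq n$, and consider
\[
 f:F\xrightarrow{\ \alpha g\ }E\otimes M(-ND)[n_0]\xrightarrow{\ s^{(n+1)a}\eta\ }F\otimes M_0[n_0].
\]
The second arrow is the composite of the maps $s^a\eta_i\otimes M((ia-N)D)[n_0]$. By~\eqref{eq:pullback} and the definition of $G$, the map $\rho^*f$ is a composite of $n+1$, and hence of $n_0+1$, $G_Y$-ghosts.

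Apply Theorem~\ref{thm:trace} to the pullback along $\rho_*$ of the trace $t$ of Lemma~\ref{lem:trace}. Since $\rho_*\cO_Y$ has generic rank one, we obtain
\[
 0=t(F\otimes\rho_*\cO_Y,f\otimes1)=s^{4a}\tr_Z(f)\quad\text{in }H^{n_0}_Z(X,M(-bD)).
\]
Applying $\beta$ gives $s^N\tr_Z(\eta g)=0$, which contradicts~\eqref{eq:nonzero}. This proves the claim.

Now let $E_0\in\Perf(X)$. Given a perfect $E_i$, the $A$-module $\Hom^*(G,E_i)$ is finite. Choose a finite sum of shifts of $G$ mapping to $E_i$ by generators of this module, and let $E_{i+1}$ be the cofiber. Each $E_i\to E_{i+1}$ is a $G$-ghost, and the fiber of $E_0\to E_{n+1}$ lies in $\langle G\rangle_{n+1}$. By the claim, this map vanishes on $U$. Hence $E_0|_U\in\langle G|_U\rangle_{n+1}$.

Every object of $D^b(U)=\Perf(U)$ is a summand of the restriction of a perfect complex on $X$ \cite[5.2.2]{TT}. Therefore $D^b(U)=\langle G|_U\rangle_{n+1}$.
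\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:lower} gives the lower bound. For the upper bound we treat the connected components separately, so we may assume that $X$ is integral. Case~(3) is Theorem~\ref{thm:upper} with $U=X$.

In the other cases, Nagata's theorem embeds $X$ as a dense open subscheme of an integral proper scheme $\overline X$ over the base. By Theorem~\ref{thm:upper}, it suffices to have $\dim\overline X=\dim X$. This holds over a field, which proves case~(1).

In case~(2), if $X$ lies in a single fiber over the base, then case~(1) applies. Otherwise $X$ dominates the base and meets a closed fiber. The dimension formula then shows that $\dim X$ and $\dim\overline X$ both exceed the dimension of the generic fiber by one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:natural}]
The evaluation map is split surjective when $E$ is a shift of $G$, so $\Psi$ vanishes on these objects. For any $w:G[i]\to E$, naturality gives $\Psi_Ew=C_G(w)\Psi_{G[i]}=0$, as in~\cite[Section~1]{MSXZ}. Thus $\Psi_E^r$ is a composite of $r$ ghosts, and its fiber lies in $\langle G\rangle_r$. By the ghost lemma, $\Psi^r_E=0$ if and only if $E\in\langle G\rangle_r$. Both assertions now follow from Theorem~\ref{thm:main}.
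\end{proof}

\end{document}
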